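# An Orlicz capacity decides which sets contain multiple points of super-Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize the Borel sets that contain $k$-multiple points of super-Brownian motion with $(1+\beta)$-stable branching, for every dimension, every $k\ge2$ and every $\beta\in(0,1]$. When $\beta=1$, the criterion shows that Perkins's sufficient capacity condition is also necessary. When $\beta<1$, it involves a Wolff energy with an additional logarithm to the power $k-1$, and no Bessel capacity can take its place. The proof rests on a nonlinear extension of Peres's theorem on intersections of independent random sets. We also find the exact order of the probability of a near intersection in the critical dimension.

## 1. Introduction

Let $X$ denote super-Brownian motion in $\mathbf R^d$ with $(1+\beta)$-stable branching, where $0<\beta\le1$. Under $\mathrm P_m$, it is the càdlàg measure-valued Markov process that starts from the finite measure $m$ and satisfies
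$$\mathrm E_m e^{-\langle X_t,f\rangle}=e^{-\langle m,V_t\rangle},\qquad \partial_tV=\tfrac12\Delta V-V^{1+\beta},\quad V_0=f\ge0 .$$
We always assume that $m\neq0$, and we set
$$p:=1+1/\beta,\qquad \gamma:=d-2p .$$
For an interval $I$, let $R(I)$ be the closure of $\bigcup_{t\in I}\operatorname{supp}X_t$. As in [7, 22], the set of *$k$-multiple points* of $X$ is
$$M_k:=\bigcup\,\bigl[R(I_1)\cap\cdots\cap R(I_k)\bigr],$$
where the union is over all pairwise disjoint compact intervals $I_1,\dots,I_k\subset(0,\infty)$.

Write $B(x,r)$ for a closed ball and $\log_+:=\max(\log,0)$. For an integer $\ell\ge0$, define
$$\varphi_{\beta,\ell}(s):=s^\beta\Bigl(\frac{2\ell}\beta+\log_+\frac1s\Bigr)^{\ell},\qquad \varphi_{\beta,\ell}(0):=0, \tag{1.1}$$
with $\varphi_{\beta,0}(s)=s^\beta$. The constant $2\ell/\beta$ is there to make the function increasing. Our main theorem identifies the sets that $M_k$ can meet.

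**Theorem 1.1.** *Let $k\ge2$, and let $A\subseteq\mathbf R^d$ be a Borel set. Put $\varphi:=\varphi_{\beta,\ell}$, where $\ell:=k-1$ if $\beta<1$ and $\ell:=0$ if $\beta=1$.*

*(i) If $\gamma>0$, then $\mathrm P_m\{M_k\cap A\ne\varnothing\}>0$ if and only if some probability measure $\mu$ with compact support in $A$ satisfies*
$$\int\mu(\mathrm dx)\int_0^1\varphi\Bigl(\frac{\mu(B(x,r))}{r^{k\gamma}}\Bigr)\frac{\mathrm dr}r<\infty. \tag{1.2}$$

*(ii) If $\gamma=0$, the same is true with (1.2) replaced by*
$$\int\mu(\mathrm dx)\int_0^1\varphi\Bigl(\mu(B(x,r))\,[\log(2/r)]^{k/\beta}\Bigr)\frac{\mathrm dr}{r\log(2/r)}<\infty. \tag{1.3}$$

*(iii) If $\gamma<0$, then $\mathrm P_m\{M_k\cap A\ne\varnothing\}>0$ whenever $A\neq\varnothing$.*

For Brownian motion, the corresponding question was studied by Tongring [24] and settled by Fitzsimmons and Salisbury [13]: one raises the kernel for a single path to the power $k$. Peres [21] showed that kernels multiply in this way for general independent random sets whose hitting probabilities are governed by quadratic energies.

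For super-Brownian motion with $\beta=1$, Dawson, Iscoe and Perkins [7] gave a necessary condition for $M_k$ to meet $A$, in terms of Hausdorff measure. Perkins [22] gave a sufficient one: positive capacity for the kernel $|x|^{-k(d-4)}$, or for $\log^k(1/|x|)$ when $d=4$. Their work determines when $M_k$ is nonempty, but the two conditions differ for general $A$. When $\beta=1$, Fubini's theorem turns (1.2) and (1.3) into Perkins's condition.

Dynkin [10], using results of Baras and Pierre [4], solved the case $k=1$ for all $\beta$: the polar sets of the range are the null sets of the Bessel capacity $\mathcal C_{2,p}$. If $\beta=1$, this capacity comes from a quadratic energy. That case of Theorem 1.1 therefore needs only [10], [21] and the decoupling in Section 5.

The main work of this paper concerns $\beta<1$. In that case second moments are infinite and there is no kernel to multiply. The natural guess is that $M_k$ is governed by the Bessel capacity with the same exponent $p$ and with codimension $k\gamma$. This guess is false.

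**Corollary 1.2.** *Suppose that $\beta<1$, $k\ge2$ and $0<k\gamma<d$. There are no $\alpha>0$ and $q>1$ such that, for all compact $K$,*
$$\mathrm P_m\{M_k\cap K\ne\varnothing\}>0\quad\Longleftrightarrow\quad\mathcal C_{\alpha,q}(K)>0.$$

Coarser properties of $M_k$ do not feel the logarithm in (1.1).

**Corollary 1.3.** *Almost surely, $M_k$ is nonempty if $k\gamma<d$ and empty if $k\gamma\ge d$. If $\gamma>0$ and $A$ is a compact set with $\dim_{\rm H}A>k\gamma$, then the essential supremum of $\dim_{\rm H}(M_k\cap A)$ is $\dim_{\rm H}A-k\gamma$.*

The logarithm reappears when one asks how close $k$ ranges come to meeting in the critical dimension. We write $a\asymp b$ when $c^{-1}b\le a\le cb$ for a finite constant $c$.

**Corollary 1.4.** *Suppose that $k\gamma=d$. Let $\Theta$ be a closed cube of diameter one. Let $R_1,\dots,R_k$ be the ranges $R([0,\infty))$ of independent copies of $X$, started from unit point masses outside $\Theta$. Then, with $\ell$ as in Theorem 1.1,*
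$$\mathrm P\Bigl\{\exists\,y\in\Theta:\ \max_{i\le k}\operatorname{dist}(y,R_i)\le\varepsilon\Bigr\}\asymp\Bigl[\log\frac1\varepsilon\,\Bigl(\log\log\frac1\varepsilon\Bigr)^{\ell}\Bigr]^{-1/\beta}\qquad\text{as }\varepsilon\downarrow0 .$$

These results come from Theorem 2.1, which computes, up to constants, the hitting probabilities of an intersection of independent random sets that are governed by Bessel capacities. The recent comparison theorems in [5, 23] concern quadratic energies. Aurillard [3] studies the recurrence and capacity of stable branching random walks. Pemantle [18] showed that infinite variance changes the polar sets of Galton–Watson trees. We know of no earlier intersection theorem for nonlinear capacities.

In Peres's method each random set is replaced by percolation on a tree. We replace it by a field that runs a heavy-tailed subcritical Galton–Watson process along every ray. When such fields are intersected, their offspring variables multiply. A product of $k$ independent variables with tail $t^{-\beta}$ has a tail of order $t^{-\beta}\log^{k-1}t$, and this produces (1.1).

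Section 2 introduces the capacities and states Theorem 2.1. Section 3 contains the estimates for branching fields, and Section 4 derives Theorem 2.1 from them. In Section 5 we decouple the self-intersections of $X$ and prove the results above.

## 2. Potential theory

### 2.1. Energies and capacities

We write $|\mu|$ for the total mass of a measure. The letters $c$ and $C$ denote positive finite constants that may change from line to line. Probability spaces are assumed complete.

A *gauge* is a function on $(0,1]$ of the form $g(r)=r^{-a}$ (the *power case*) or $g(r)=[\log_2(2/r)]^a$ (the *logarithmic case*), where $a>0$. Let $\varphi=\varphi_{\beta,\ell}$, where for the moment $\beta>0$ is arbitrary. Since $s\varphi'(s)/\varphi(s)\in[\beta/2,\beta]$,
$$t^\beta\varphi(s)\le\varphi(ts)\le t^{\beta/2}\varphi(s)\qquad(s\ge0,\ 0<t\le1). \tag{2.1}$$
Define
$$\mathrm I_{g,\varphi}(\mu):=\int\mu(\mathrm dx)\int_0^1\varphi\bigl(g(r)\mu(B(x,r))\bigr)\frac{|g'(r)|}{g(r)}\,\mathrm dr,$$
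and, for compact $K$,
$$\operatorname{Cap}_{g,\varphi}(K):=\sup\{|\mu|:\ \mu\text{ is a finite measure on }K,\ \mathrm I_{g,\varphi}(\mu)\le|\mu|\}.$$
By (2.1), a measure $\mu$ on $K$ and a number $L\ge1$ satisfy
$$\mathrm I_{g,\varphi}(\mu)\le L|\mu|\quad\Longrightarrow\quad\operatorname{Cap}_{g,\varphi}(K)\ge L^{-2/\beta}|\mu|. \tag{2.2}$$
In particular, $K$ has positive capacity exactly when it carries a probability measure of finite energy.

Let $G_\alpha$ be the Bessel kernel, let $q>1$, and put $q'=q/(q-1)$. The Bessel capacity of a compact set is
$$\mathcal C_{\alpha,q}(K)=\sup_\mu\|G_\alpha*\mu\|_{q'}^{-q},$$
where $\mu$ ranges over the probability measures on $K$ [1, Theorem 2.2.7]. Points have positive capacity when $\alpha q>d$. When $\alpha q\le d$, Wolff's inequality [1, Section 4.5] states that
$$\|G_\alpha*\mu\|_{q'}^{q'}\asymp\int\mu(\mathrm dx)\int_0^1\Bigl(\frac{\mu(B(x,r))}{r^{d-\alpha q}}\Bigr)^{1/(q-1)}\frac{\mathrm dr}r .$$
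By homogeneity, this gives
$$\mathcal C_{\alpha,q}\asymp\operatorname{Cap}_{g_{\alpha,q},\,\varphi_{1/(q-1),0}},\qquad g_{\alpha,q}(r):=\begin{cases}r^{-(d-\alpha q)},&\alpha q<d,\\ [\log_2(2/r)]^{q-1},&\alpha q=d.\end{cases} \tag{2.3}$$

### 2.2. Intersections of independent sets

Fix $k\ge1$, and numbers $\alpha_i>0$ and $p_i\ge2$ for $1\le i\le k$. Assume that either $\alpha_ip_i<d$ for all $i$, or $\alpha_ip_i=d$ for all $i$. Put
$$\beta_i:=\frac1{p_i-1},\qquad\beta:=\min_i\beta_i,\qquad \ell:=\begin{cases}\#\{i:\beta_i=\beta\}-1,&\beta<1,\\0,&\beta=1,\end{cases}$$
and let
$$g:=\prod_{i=1}^kg_{\alpha_i,p_i},\qquad\varphi:=\varphi_{\beta,\ell}. \tag{2.4}$$

**Theorem 2.1.** *Let $Y_1,\dots,Y_k$ be independent random closed subsets of $\mathbf R^d$. Let $K$ range over the compact subsets of a closed cube $\Theta$ of diameter one.*

*(a) If $\mathrm P\{Y_i\cap K\ne\varnothing\}\asymp\mathcal C_{\alpha_i,p_i}(K)$ for each $i$, uniformly in $K$, then uniformly in $K$,*
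$$\mathrm P\{Y_1\cap\dots\cap Y_k\cap K\ne\varnothing\}\asymp\operatorname{Cap}_{g,\varphi}(K).$$

*(b) Suppose only that, for all $i$ and $K$, $\mathrm P\{Y_i\cap K\ne\varnothing\}>0$ if and only if $\mathcal C_{\alpha_i,p_i}(K)>0$. Then $\mathrm P\{Y_1\cap\dots\cap Y_k\cap K\ne\varnothing\}>0$ if and only if $\operatorname{Cap}_{g,\varphi}(K)>0$.*

The case $p_1=\dots=p_k=2$ is due to Peres [21].

The theorem applies to sets other than ranges. For example, at a fixed time $t>0$, the polar sets of $\operatorname{supp}X_t$ are the null sets of $\mathcal C_{2/(1+\beta),p}$ [11]. Hence the criteria (1.2) and (1.3), with $d-2/\beta$ in place of $\gamma$, also govern the intersection of $k$ independent supports at fixed times.

### 2.3. Passage to a tree

Let $g$ be any gauge, and let $\varphi$ be any function of the form (1.1). Set $r_n:=2^{-n}$ in the power case and $r_n:=2^{1-2^n}$ in the logarithmic case. In both cases there is $\Lambda\in(0,1)$ such that
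$$g(r_n)=\Lambda^{-n}\qquad(n\ge0).$$

Divide $\Theta$ into congruent closed cubes of diameter $r_n$. These cubes form level $n$ of a tree $T$, ordered by inclusion, with root $o=\Theta$. We write $|v|$ for the level of a vertex and $v_n$ for its ancestor at level $n$. The rays $x=(x_n)_{n\ge0}$ form a compact space $\partial T$. The map $\pi:\partial T\to\Theta$ given by $\{\pi(x)\}=\bigcap_nx_n$ is continuous and onto.

For a measure $\nu$ on $\partial T$, let $\nu(v)$ be the mass of the rays through $v$. For $N\le\infty$, put
$$e_n(\nu):=\sum_{|v|=n}\nu(v)\,\varphi(\Lambda^{-n}\nu(v)),\qquad\mathcal E_N(\nu):=\sum_{n=0}^Ne_n(\nu).$$
For closed $F\subseteq\partial T$, let $F_N:=\{x_N:x\in F\}$ and
$$\operatorname{cap}_N(F):=\sup\{|\nu|:\ \nu\text{ is a finite measure on }F,\ \mathcal E_N(\nu)\le|\nu|\}.$$
The analogue of (2.2) holds for $\operatorname{cap}_N$. As $N$ increases, the admissible measures form a decreasing sequence of weakly compact sets. Therefore
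$$\operatorname{cap}_N(F)\downarrow\operatorname{cap}_\infty(F). \tag{2.5}$$

If $F$ is nonempty and $\nu$ is carried by $F$, then the vertices at level $n$ with $\nu(v)\ge|\nu|/(2\#F_n)$ carry at least half of the mass. Hence
$$e_n(\nu)\ge\frac{|\nu|}2\,\varphi\Bigl(\frac{\Lambda^{-n}|\nu|}{2\,\#F_n}\Bigr). \tag{2.6}$$

The next lemma adapts a familiar comparison; see [19] for quadratic energies and [2] for powers.

**Lemma 2.2.** *Uniformly over closed $F\subseteq\partial T$, $\operatorname{Cap}_{g,\varphi}(\pi F)\asymp\operatorname{cap}_\infty(F)$.*

*Proof.* Let $\nu$ be a finite measure on $\partial T$, let $\mu$ be its image under $\pi$, and put
$$J(r):=\int\varphi\bigl(g(r)\mu(B(\pi x,r))\bigr)\,\nu(\mathrm dx).$$
Suppose that $r_{n+1}\le r\le r_n$. Write $u\sim v$ if $u$ and $v$ are cubes of level $n$ at distance at most $r_n$. Each cube has a bounded number of such neighbors, itself included, and
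$$\nu(x_{n+1})\le\mu(B(\pi x,r))\le\sum_{u\sim x_n}\nu(u).$$
It follows from (2.1) that
$$c\,e_{n+1}(\nu)\le J(r)\le C\sum_{|v|=n}\max_{u\sim v}\nu(u)\varphi(\Lambda^{-n}\nu(u))\le C\,e_n(\nu).$$
The integral of $|g'|/g$ over $[r_{n+1},r_n]$ equals $\log(1/\Lambda)$. Also $e_0\le Ce_1$, because the root has $2^d$ children. Thus $\mathrm I_{g,\varphi}(\mu)\asymp\mathcal E_\infty(\nu)$.

Every measure on $\pi F$ is the image of a measure on $F$, since $\pi:F\to\pi F$ has a Borel right inverse. Now apply (2.2) and its analogue on the tree. ∎

## 3. Analysis of branching fields

In this section and the next, $g$ and $\varphi$ are given by (2.4). Define $\lambda_i\in(0,1)$ by $g_{\alpha_i,p_i}(r_n)=\lambda_i^{-n}$, so that $\Lambda=\lambda_1\cdots\lambda_k$.

Let $\xi^1,\dots,\xi^k$ be independent nonnegative integer-valued variables with generating functions
$$\mathrm Ez^{\xi^i}=1-\lambda_i(1-z)+\frac{\lambda_i}{1+\beta_i}(1-z)^{1+\beta_i}. \tag{3.1}$$
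These are probability generating functions: the right side is positive at $0$, equals one at $1$, and its derivative $\lambda_i[1-(1-z)^{\beta_i}]$ has nonnegative Taylor coefficients. We have $\mathrm E\xi^i=\lambda_i$. Put
$$\Xi:=\xi^1\cdots\xi^k .$$

Define independent fields $Z^1,\dots,Z^k$ on $T$ by $Z^i_o:=1$ and
$$Z^i_w:=\sum_{j=1}^{Z^i_v}\xi^i_{w,j}\qquad\text{for each child $w$ of }v,$$
where the $\xi^i_{w,j}$ are independent copies of $\xi^i$. Along each ray, $Z^i$ is a Galton–Watson process. Let
$$\Gamma^i_N:=\{x\in\partial T:Z^i_{x_N}>0\},\qquad\Gamma^i_\infty:=\bigcap_N\Gamma^i_N,\qquad U_v:=\prod_{i=1}^kZ^i_v .$$
For closed $F\subseteq\partial T$ and $N\le\infty$, we wish to estimate
$$h_N(F):=\mathrm P\{\Gamma^1_N\cap\dots\cap\Gamma^k_N\cap F\ne\varnothing\}.$$
When $N$ is finite, this is the probability that $U_v>0$ for some $v\in F_N$. No constant in this section depends on $N$ or $F$.

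For a nonnegative random variable $M$, let $D_M(s):=\mathrm E[1-e^{-sM}]$. A hat denotes size-biasing, so that $\mathrm Ef(\widehat M)=\mathrm E[Mf(M)]/\mathrm EM$. Size-biasing a product of independent variables amounts to size-biasing each factor independently.

**Lemma 3.1.** *We have $D_{\widehat\Xi}(s)\ge c\varphi(s)$ for $0\le s\le1$. Moreover, $D_{\widehat U_v}(s)\le C\varphi(s)$ for all $s\ge0$ and all vertices $v$.*

*Proof.* We first show that
$$D_{\widehat\Xi}(s)\asymp\varphi(s)\qquad(0\le s\le1). \tag{3.2}$$
The generating function of $\widehat\xi^{\,i}$ is $z[1-(1-z)^{\beta_i}]$. If $\beta_i=1$, then $\widehat\xi^{\,i}=2$, and this proves (3.2) when $\beta=1$. If $\beta_i<1$, then
$$\mathrm P\{\widehat\xi^{\,i}>n+1\}=\prod_{j=1}^n\Bigl(1-\frac{\beta_i}j\Bigr)\asymp n^{-\beta_i}\qquad(n\ge1).$$

Suppose that $\beta<1$. Write $\widehat\Xi=\Pi M$, where $\Pi$ is the product of the $\ell+1$ factors with $\beta_i=\beta$. Each of these factors lies stochastically between two constant multiples of $e^{\tau/\beta}$, where $\tau$ is a standard exponential variable. A sum of $\ell+1$ independent copies of $\tau$ has a gamma law, so
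$$\mathrm P\{\Pi>t\}\asymp t^{-\beta}(1+\log t)^\ell\qquad(t\ge1).$$
Since $\beta<1$, for $0<s\le1$ we obtain
$$D_\Pi(s)\asymp\mathrm E[1\wedge s\Pi]=s\int_0^{1/s}\mathrm P\{\Pi>t\}\,\mathrm dt\asymp\varphi(s).$$
The bound $D_\Pi\le C\varphi$ is trivial for $s>1$. The remaining factor $M$ is independent of $\Pi$, and it satisfies $M\ge1$ and $\mathrm EM^\beta<\infty$. By (2.1),
$$D_\Pi(s)\le D_{\widehat\Xi}(s)=\mathrm ED_\Pi(sM)\le C\varphi(s)\,\mathrm EM^\beta .$$
This proves (3.2). It also follows that $D_{\widehat\Xi}\le C\varphi$ on $[0,\infty)$.

Next fix $i$, and let $f_j$ be the $j$th iterate of the function in (3.1). Then $1-f_j(z)\le\lambda_i^j(1-z)$. If $|v|=n$, the generating function of $\widehat Z^i_v$ is
$$\lambda_i^{-n}zf_n'(z)=z\prod_{j=0}^{n-1}\bigl[1-(1-f_j(z))^{\beta_i}\bigr].$$
With $z=e^{-s}$, we find that
$$D_{\widehat Z^i_v}(s)\le(1-z)+\frac{(1-z)^{\beta_i}}{1-\lambda_i^{\beta_i}}\le C(1-z)^{\beta_i}\le C\,D_{\widehat\xi^{\,i}}(s).$$
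This holds for every $s\ge0$. We may therefore replace the factors of $\widehat U_v$ one at a time, conditioning on the others. The result is $D_{\widehat U_v}\le CD_{\widehat\Xi}\le C\varphi$. ∎

For the lower bound on $h_N$, size-biasing in the manner of Lyons, Pemantle and Peres [16] takes the place of the second moment method.

**Lemma 3.2.** *For finite $N$, $h_N(F)\ge c\operatorname{cap}_N(F)$.*

*Proof.* Let $\nu$ be a finite measure on $F$, and put
$$W:=\Lambda^{-N}\sum_{|v|=N}\nu(v)U_v .$$
For $|v|=N$, let $\widehat{\mathrm P}_v$ be the probability measure with density $\Lambda^{-N}U_v$ with respect to $\mathrm P$. Then
$$h_N(F)\ge\mathrm P\{W>0\}=\sum_{|v|=N,\ \nu(v)>0}\nu(v)\,\widehat{\mathrm E}_v[1/W]. \tag{3.3}$$

Let $\mathcal G_v$ be generated by the variables $Z^i_{v_n}$, for $i\le k$ and $n\le N$. The density of $\widehat{\mathrm P}_v$ is $\mathcal G_v$-measurable, so the change of measure does not affect conditional expectations given $\mathcal G_v$. If $|u|=N$ and $v_n$ is the last common ancestor of $u$ and $v$, then $\mathrm E[U_u\mid\mathcal G_v]=\Lambda^{N-n}U_{v_n}$. Hence
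$$\widehat{\mathrm E}_v[W\mid\mathcal G_v]\le V:=\sum_{n=0}^N\Lambda^{-n}\nu(v_n)U_{v_n}.$$

The sequence $\Lambda^{-n}U_{v_n}$ is a martingale, so under $\widehat{\mathrm P}_v$ each $U_{v_n}$ has its size-biased law. Conditional Jensen's inequality and Lemma 3.1 give
$$\widehat{\mathrm E}_v\frac1W\ge\widehat{\mathrm E}_v\frac1V\ge\widehat{\mathrm E}_ve^{-V}\ge1-\sum_{n=0}^ND_{\widehat U_{v_n}}\bigl(\Lambda^{-n}\nu(v_n)\bigr)\ge1-C\sum_{n=0}^N\varphi\bigl(\Lambda^{-n}\nu(v_n)\bigr).$$
By (3.3), $h_N(F)\ge|\nu|-C\mathcal E_N(\nu)$.

Now suppose that $\mathcal E_N(\nu)\le|\nu|$, and apply this bound to $t\nu$ with $0<t\le1$. We get $h_N(F)\ge t(1-Ct^{\beta/2})|\nu|$. A small fixed $t$ proves the lemma. ∎

The upper bound compares the $k$ fields with a single field whose offspring variable is $\Xi$. It uses the convexity argument by which one counts complete $k$-partite hypergraphs; compare Erdős [12].

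**Lemma 3.3.** *Let $\zeta^i_j$, for $i\le k$ and $j\ge1$, be independent random elements whose laws depend only on $i$. For measurable $H$ with values in $[0,1]$ and integers $m_1,\dots,m_k\ge1$,*
$$\mathrm E\prod_{j_1\le m_1,\dots,j_k\le m_k}H(\zeta^1_{j_1},\dots,\zeta^k_{j_k})\ge\bigl[\mathrm EH(\zeta^1_1,\dots,\zeta^k_1)\bigr]^{m_1\cdots m_k}.$$

*Proof.* Call the left side $A(m_1,\dots,m_k)$. Given all $\zeta^i_j$ with $i\ge2$, the product splits into $m_1$ independent, identically distributed factors. Jensen's inequality yields
$$A(m_1,m_2,\dots,m_k)\ge A(1,m_2,\dots,m_k)^{m_1}.$$
Repeat this in the other coordinates. ∎

We now turn a recursion for the hitting probability into a measure of bounded energy. Recursions on trees were related to capacities by Lyons [15], and to nonlinear capacities by Pemantle and Peres [20].

**Lemma 3.4.** *For finite $N$, $h_N(F)\le C\operatorname{cap}_N(F)$.*

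*Proof.* We may assume that $F\ne\varnothing$. We consider only the vertices of $F_N$ and their ancestors. Sums and products over $w$ run over the children of $v$ in this subtree.

*Step 1: The recursion.* Start each of the $k$ fields afresh from one individual at $v$. Let $q_v$ be the probability that $U_u=0$ for every $u\in F_N$ that descends from $v$ or equals $v$. Then $q_v=0$ on $F_N$, and $h_N(F)=1-q_o$.

Suppose instead that, for each $i$, the $i$th field starts from $m_i\ge1$ individuals at $w$. It is then a sum of $m_i$ independent fields with one ancestor each. We have $U_u>0$ exactly when some choice of $k$ ancestors, one for each $i$, all have descendants at $u$. By Lemma 3.3, the probability that this happens at no $u\in F_N$ is at least $q_w^{m_1\cdots m_k}$. With the convention $0^0=1$, the bound also holds when some $m_i=0$. Different children of $v$ evolve independently, so
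$$q_v\ge\prod_w\mathrm E\bigl[q_w^{\,\Xi}\bigr]\qquad(|v|<N). \tag{3.4}$$

Let $\Psi(s):=-\log\mathrm Ee^{-s\Xi}$. This function is increasing and concave, and $\Psi(0)=0$. Also, $\Psi(\infty)=-\log\mathrm P\{\Xi=0\}$ is finite, because $\mathrm E\Xi=\Lambda<1$. Put $S_v:=\infty$ on $F_N$, and define recursively
$$Q_v:=\Psi(S_v)/\Lambda\quad(|v|\le N),\qquad S_v:=\Lambda\sum_wQ_w\quad(|v|<N).$$
Then $0<Q_v\le Q_*:=\Psi(\infty)/\Lambda$. By (3.4) and induction, $q_v\ge e^{-S_v}$. The concavity of $\Psi$ now gives
$$h_N(F)\le1\wedge S_o\le\Psi(S_o)/\Psi(1)\le CQ_o . \tag{3.5}$$

*Step 2: The loss at a vertex.* Write $D:=D_{\widehat\Xi}$. Since $\Xi$ is integer-valued,
$$\mathrm E[1-e^{-s\Xi}]\le\mathrm E[\Xi(1-e^{-s\Xi})]=\Lambda D(s).$$
Therefore
$$\Psi'(s)=\frac{\Lambda(1-D(s))}{\mathrm Ee^{-s\Xi}}\le\frac{\Lambda(1-D(s))}{1-\Lambda D(s)}\le\Lambda\bigl[1-(1-\Lambda)D(s)\bigr].$$
The function $D$ is concave and vanishes at zero, so $\int_0^sD\ge sD(s)/2$. Integration yields
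$$\Psi(s)\le\Lambda s\bigl[1-\tfrac12(1-\Lambda)D(s)\bigr].$$
For $|v|<N$, put $\rho_v:=Q_v/S_v$. Then $0<\rho_v\le1$, and
$$1-\rho_v\ge cD(S_v)\ge cD(Q_v)\ge c\varphi(Q_v). \tag{3.6}$$
The last inequality uses Lemma 3.1 and $Q_v\le Q_*$.

*Step 3: The measure.* Define
$$\theta_v:=\prod_{n<|v|}\rho_{v_n},\qquad\nu(v):=\Lambda^{|v|}\theta_vQ_v .$$
For $|v|<N$ we have $\sum_w\nu(w)=\Lambda^{|v|}\theta_v\rho_vS_v=\nu(v)$. These numbers therefore come from a measure $\nu$ on $F$ with $|\nu|=Q_o$: for each $v\in F_N$, put the mass $\nu(v)$ on one ray of $F$ through $v$.

Fix $v\in F_N$. By (2.1), (3.6) and the inequality $1-\rho\le(2/\beta)(1-\rho^{\beta/2})$,
$$\begin{aligned}\sum_{n=0}^N\varphi\bigl(\Lambda^{-n}\nu(v_n)\bigr)&\le\varphi(Q_*)+C\sum_{n<N}\theta_{v_n}^{\beta/2}(1-\rho_{v_n})\\&\le\varphi(Q_*)+C\sum_{n<N}\bigl(\theta_{v_n}^{\beta/2}-\theta_{v_{n+1}}^{\beta/2}\bigr)\le C .\end{aligned}$$
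Multiply by $\nu(v)$ and sum over $v\in F_N$ to obtain $\mathcal E_N(\nu)\le C|\nu|$. Hence $\operatorname{cap}_N(F)\ge cQ_o$, and (3.5) completes the proof. ∎

## 4. Proof of Theorem 2.1

By compactness, $h_N(F)\downarrow h_\infty(F)$. Lemmas 3.2 and 3.4, together with (2.5), show that
$$h_N(F)\asymp\operatorname{cap}_N(F)\qquad\text{uniformly over closed $F$ and }N\le\infty. \tag{4.1}$$

Let $\operatorname{cap}^i_N$ be the tree capacity built from $\lambda_i$ and $\varphi_{\beta_i,0}$. Applied to the $i$th field alone, (4.1) reads
$$\mathrm P\{\Gamma^i_N\cap F\ne\varnothing\}\asymp\operatorname{cap}^i_N(F). \tag{4.2}$$
By Lemma 2.2 and (2.3),
$$\operatorname{cap}^i_\infty(F)\asymp\mathcal C_{\alpha_i,p_i}(\pi F). \tag{4.3}$$

Put $Y_i^*:=\pi^{-1}(Y_i\cap\Theta)$. This set meets $F$ exactly when $Y_i$ meets $\pi F$. Under the hypothesis of (a), it follows that
$$\mathrm P\{Y^*_i\cap F\ne\varnothing\}\asymp\mathrm P\{\Gamma^i_\infty\cap F\ne\varnothing\}\qquad\text{uniformly over closed }F. \tag{4.4}$$

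We finish with the replacement argument of Peres [21]. Take the fields independent of $Y_1,\dots,Y_k$. For $i=1,\dots,k$ in turn, apply (4.4) conditionally on the closed set
$$F=\pi^{-1}(K)\cap\bigcap_{j<i}\Gamma^j_\infty\cap\bigcap_{j>i}Y^*_j ,$$
which is independent of $(Y_i^*,\Gamma^i_\infty)$. After $k$ steps we have
$$\mathrm P\{Y_1\cap\dots\cap Y_k\cap K\ne\varnothing\}\asymp h_\infty(\pi^{-1}K)\asymp\operatorname{Cap}_{g,\varphi}(K),$$
by (4.1) and Lemma 2.2. This proves (a).

Under the hypothesis of (b), the two sides of (4.4) vanish for the same sets $F$. Each replacement then preserves whether the intersection probability is zero, which proves (b). ∎

## 5. Proofs of Theorem 1.1 and its corollaries

We use the following known properties of $X$.

**(S1)** The sum of independent processes with laws $\mathrm P_m$ and $\mathrm P_{m'}$ has law $\mathrm P_{m+m'}$. The mean of $X_t$ is the convolution of $m$ with the heat kernel. At positive times, $X$ is the sum of the atoms of a Poisson process with intensity $\int m(\mathrm dx)\,\mathbf N_x$. The excursion measure $\mathbf N_x$ is a translate of $\mathbf N_0$, is Markovian with the transition kernels of $X$, and satisfies $\mathbf N_x\{X_t\ne0\}=(\beta t)^{-1/\beta}$. The scaling $X_t(\cdot)\mapsto a^{-2/\beta}X_{a^2t}(a\,\cdot)$ sends $\mathbf N_0$ to $a^{-2/\beta}\mathbf N_0$. See [9, Chapter 4]; the scaling follows from the equation for $V$.

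**(S2)** For every $r>0$, $\mathrm P_{\delta_x}$-almost surely, $R([0,t])\subseteq B(x,r)$ for all small $t$. See Dawson and Vinogradov [8].

**(S3)** A compact set $K$ satisfies $\mathrm P_{\delta_x}\{R([0,\infty))\cap K\ne\varnothing\}=0$ for all $x\notin K$ if and only if $\mathcal C_{2,p}(K)=0$. This is Dynkin's theorem [10].

**(S4)** If $\gamma>0$, and $K$ ranges over the compact subsets of a fixed compact set that does not contain $x$, then
$$\mathrm P_{\delta_x}\{R([0,\infty))\cap K\ne\varnothing\}\asymp\mathcal C_{2,p}(K).$$
Indeed, by [10] the probability is $1-e^{-u(x)}$, where $u$ is the maximal solution of $\frac12\Delta u=u^{1+\beta}$ off $K$. The estimate $u(x)\asymp\mathcal C_{2,p}(K)$ is contained in the two-sided bounds of Labutin [14] and of Marcus and Véron [17]. We need (S4) only for Corollary 1.4.

First we localize (S3) in time.

**Lemma 5.1.** *Let $K$ be compact, let $m\ne0$, and let $J=[a,b]$ with $0<a<b$. Then $\mathrm P_m\{R(J)\cap K\ne\varnothing\}>0$ if and only if $\mathcal C_{2,p}(K)>0$.*

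*Proof.* For a compact interval $I\subset(0,\infty)$, put $u_I(x):=\mathbf N_x\{R(I)\cap K\ne\varnothing\}$. Only finitely many excursions contribute to $R(I)$. By (S1) and the Markov property, for $t>0$,
$$\mathrm P_m\{R(I+t)\cap K\ne\varnothing\}=\mathrm E_m\bigl[1-e^{-\langle X_t,u_I\rangle}\bigr].$$
The heat kernel is strictly positive, so the right side vanishes if and only if $u_I=0$ Lebesgue-almost everywhere.

Two compact intervals of equal length in $(0,\infty)$ are right translates of a third such interval. Hence the positivity of $\mathrm P_m\{R(J)\cap K\ne\varnothing\}$ depends neither on $m$ nor on the position of $J$. It does not depend on the length of $J$ either, because $J$ can be covered by finitely many intervals in $(0,\infty)$ of any given positive length.

If $\mathcal C_{2,p}(K)=0$, then $K$ is Lebesgue-null, and $u_I=0$ off $K$ by (S3). The probability is then zero.

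If $\mathcal C_{2,p}(K)>0$, then (S3) provides $x\notin K$ from which the range meets $K$ with positive probability. By (S2) and extinction in finite time, $\mathrm P_{\delta_x}\{R([1/n,n])\cap K\ne\varnothing\}>0$ for some $n\ge2$. ∎

Let $Y_1,Y_2,\dots$ be independent copies of $R([1,2])$ under $\mathrm P_{\delta_0}$, independent of $X$. The next proof follows the induction that Dalang, Khoshnevisan, Nualart, Wu and Xiao [6, Theorem 5.1] used for the Brownian sheet. Here we must also allow for extinction.

**Proposition 5.2.** *Let $I_1,\dots,I_k\subset(0,\infty)$ be disjoint compact intervals of positive length. For every $m\ne0$ and every compact $K$,*
$$\mathrm P_m\Bigl\{K\cap\bigcap_{j=1}^kR(I_j)\ne\varnothing\Bigr\}>0\quad\Longleftrightarrow\quad\mathrm P\Bigl\{K\cap\bigcap_{j=1}^kY_j\ne\varnothing\Bigr\}>0. \tag{5.1}$$

*Proof.* The case $k=1$ follows from Lemma 5.1. For $k\ge2$, number the intervals from left to right, and choose $s$ strictly between $I_{k-1}$ and $I_k$. The compact set
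$$G:=K\cap R(I_1)\cap\dots\cap R(I_{k-1})$$
is determined by $X$ up to time $s$. By the Markov property and Lemma 5.1, the left statement in (5.1) is equivalent to
$$\mathrm P_m\{\mathcal C_{2,p}(G)>0,\ X_s\ne0\}>0. \tag{5.2}$$

By Lemma 5.1 again, the condition
$$\mathrm P_m\{\mathcal C_{2,p}(G)>0\}>0 \tag{5.3}$$
holds exactly when $G$ meets $Y_k$ with positive probability. Condition on $Y_k$, and apply the induction hypothesis to $K\cap Y_k$. This shows that (5.3) is equivalent to the right statement in (5.1). In particular, its validity does not depend on $m$.

It remains to show that (5.3) implies (5.2). Write $X=X'+X''$, where the summands are independent with law $\mathrm P_{m/2}$. The set $G$ contains the corresponding set for $X'$, and $X_s\ge X''_s$. So the probability in (5.2) is at least
$$\mathrm P_{m/2}\{\mathcal C_{2,p}(G)>0\}\cdot\mathrm P_{m/2}\{X_s\ne0\}>0.\qquad∎$$

**Proof of Theorem 1.1.** Disjoint compact intervals can be enlarged slightly. In the definition of $M_k$ we may therefore use only intervals of positive length with rational endpoints. Thus $M_k$ is a countable union of random closed sets.

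By Choquet's capacitability theorem, $M_k$ meets $A$ with positive probability if and only if it meets some compact $K\subseteq A$ with positive probability. We may require that $K$ lie in a cube of diameter one. Proposition 5.2 gives
$$\mathrm P_m\{M_k\cap K\ne\varnothing\}>0\quad\Longleftrightarrow\quad\mathrm P\{Y_1\cap\dots\cap Y_k\cap K\ne\varnothing\}>0. \tag{5.4}$$

If $\gamma<0$, points have positive $\mathcal C_{2,p}$-capacity. By Lemma 5.1 and independence, the right side of (5.4) holds for every singleton. This proves (iii).

If $\gamma\ge0$, Lemma 5.1 verifies the hypothesis of Theorem 2.1(b) with $\alpha_i=2$ and $p_i=p$. So the right side of (5.4) holds exactly when $K$ carries a probability measure of finite energy $\mathrm I_{g,\varphi}$. Here $g(r)=r^{-k\gamma}$ if $\gamma>0$, and $g(r)=[\log_2(2/r)]^{k/\beta}$ if $\gamma=0$. Finiteness of this energy is (1.2) or (1.3), respectively.

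Finally, finite energy is preserved when a measure is restricted to a cube of positive mass and normalized. This proves (i) and (ii). ∎

**Proof of Corollary 1.2.** Let $(a_n)_{n\ge2}$ be positive, with $a_{n+1}/a_n\to1$. Since $0<k\gamma<d$, the increments of $\lfloor k\gamma n-\log_2a_n\rfloor$ eventually lie in $\{0,\dots,d\}$. The dyadic tree therefore has a subtree in which vertices of equal level have equally many children, and whose set of rays $F$ satisfies
$$\#F_n\asymp2^{k\gamma n}/a_n .$$

Put $K:=\pi F$. The uniform measure on $F$ attains the bound (2.6), up to a constant, at every level. By Lemma 2.2 and Theorem 1.1,
$$\mathrm P_m\{M_k\cap K\ne\varnothing\}>0\quad\Longleftrightarrow\quad\sum_n\varphi_{\beta,k-1}(a_n)<\infty. \tag{5.5}$$
Given $\alpha$ and $q$, put $s:=d-\alpha q$ and $b:=1/(q-1)$. If $s>0$, the same argument and (2.3) give
$$\mathcal C_{\alpha,q}(K)>0\quad\Longleftrightarrow\quad\sum_n\bigl(2^{(s-k\gamma)n}a_n\bigr)^b<\infty. \tag{5.6}$$

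In each of the following cases, $K$ has exactly one of the two properties.

- If $s<k\gamma$, take $a_n=1$. The series in (5.5) diverges. The image $\mu$ of the uniform measure satisfies $\mu(B(x,r))\le Cr^{k\gamma}$, so $\mathcal C_{\alpha,q}(K)>0$, also when $s\le0$.
- If $s>k\gamma$, take $a_n=n^{-2/\beta}$. Only the series in (5.5) converges.
- If $s=k\gamma$ and $b<\beta$, take $a_n=n^{-1/b}$. Only the series in (5.5) converges.
- If $s=k\gamma$ and $b\ge\beta$, take $a_n=(n\log^2n)^{-1/\beta}$. The series in (5.6) converges. The terms in (5.5) are of order $(\log n)^{k-3}/n$, and their sum diverges because $k\ge2$. ∎

**Proof of Corollary 1.3.** If $k\gamma\ge d$, then (2.6) shows that every probability measure $\nu$ on the boundary of the dyadic tree has $e_n(\nu)\ge\frac12\varphi(\frac12)$ for all $n$. By Lemma 2.2 and Theorem 1.1, $M_k=\varnothing$ almost surely.

If $k\gamma<d$, then $\mathrm P_m\{M_k\ne\varnothing\}>0$ for every $m\ne0$. This follows from Theorem 1.1, with normalized Lebesgue measure on a cube when $\gamma\ge0$. The Markov property at time one gives $\mathbf N_0\{M_k\ne\varnothing\}>0$. This event is invariant under the scaling in (S1), so its measure is infinite. Hence, almost surely, some excursion of $X$ has $k$-multiple points, and so does $X$.

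For the last assertion we use the standard codimension argument. By a finite covering, we may assume that $A$ lies in a cube $\Theta$ of diameter one. Fix $s\in(0,d)$. Let $Y_0$ be an independent fractal percolation set in $\Theta$ with retention probability $2^{-s}$. It meets a compact $K\subseteq\Theta$ with positive probability exactly when $K$ has positive Riesz capacity of order $s$, that is, when $\mathcal C_{(d-s)/2,2}(K)>0$ [21].

Apply (5.4) conditionally on $Y_0$, and then Theorem 2.1(b) to $Y_0,\dots,Y_k$. With $g(r)=r^{-k\gamma-s}$, we obtain
$$\mathrm P\{M_k\cap A\cap Y_0\ne\varnothing\}>0\quad\Longleftrightarrow\quad\operatorname{Cap}_{g,\varphi}(A)>0. \tag{5.7}$$
By Frostman's lemma, the capacity is positive if $\dim_{\rm H}A>k\gamma+s$. It vanishes if $\dim_{\rm H}A<k\gamma+s$, because a measure $\mu$ of finite energy satisfies $\mu(B(x,r))=o(r^{k\gamma+s})$ at $\mu$-almost every $x$.

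Now condition on $X$ instead. The probability in (5.7) is positive if $\dim_{\rm H}(M_k\cap A)>s$ with positive probability. It is zero if $\dim_{\rm H}(M_k\cap A)<s$ almost surely. Letting $s$ approach $\dim_{\rm H}A-k\gamma$ from both sides completes the proof. ∎

**Proof of Corollary 1.4.** We use Sections 3 and 4 with $\alpha_i=2$ and $p_i=p$, so that $\lambda_i=2^{-\gamma}$ and $\Lambda=2^{-d}$. Take $\varepsilon$ small, and choose $N$ with $2^{-N}\le\varepsilon<2^{1-N}$. Define
$$L_i^-:=\{x\in\partial T:x_N\cap R_i\ne\varnothing\},\qquad L_i^+:=\{x\in\partial T:\operatorname{dist}(x_N,R_i)\le\varepsilon\}.$$
The event in the corollary contains $\{\bigcap_iL_i^-\ne\varnothing\}$ and is contained in $\{\bigcap_iL_i^+\ne\varnothing\}$.

Let $F\subseteq\partial T$ be closed. Let $F'$ consist of all rays through $F_N$, and let $K:=\pi F'$ be the union of the cubes in $F_N$. The closed $\varepsilon$-neighborhood of $K$ is covered by a bounded number of translates of $K$. Since $\mathcal C_{2,p}$ is subadditive and translation invariant, (S4) and (4.3) give
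$$\mathrm P\{L_i^\pm\cap F\ne\varnothing\}\asymp\mathcal C_{2,p}(K)\asymp\operatorname{cap}^i_\infty(F').$$

We have $\operatorname{cap}^i_\infty(F')\le\operatorname{cap}^i_N(F')=\operatorname{cap}^i_N(F)$. Conversely, spread a measure on $F$ uniformly below level $N$. The terms of its energy for $\operatorname{cap}^i$ then satisfy $e_{N+j}=2^{-(d-\gamma)\beta j}e_N$. Therefore $\operatorname{cap}^i_\infty(F')\asymp\operatorname{cap}^i_N(F)$. By (4.2),
$$\mathrm P\{L_i^\pm\cap F\ne\varnothing\}\asymp\mathrm P\{\Gamma^i_N\cap F\ne\varnothing\},$$
uniformly in $F$ and in small $\varepsilon$. The replacement argument of Section 4 now shows that the probability in the corollary is comparable to $h_N(\partial T)\asymp\operatorname{cap}_N(\partial T)$.

The uniform measure of mass $a$ has $\mathcal E_N=(N+1)\,a\,\varphi(a)$. By (2.6), every measure of mass $a$ has $\mathcal E_N\ge(N+1)(a/2)\varphi(a/2)$. Hence
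$$\varphi^{-1}\Bigl(\frac1{N+1}\Bigr)\le\operatorname{cap}_N(\partial T)\le2\,\varphi^{-1}\Bigl(\frac2{N+1}\Bigr).$$
Both bounds are of order $[N(\log N)^\ell]^{-1/\beta}$, and $N\asymp\log(1/\varepsilon)$. ∎
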